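\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\tG}{\widetilde G}\newcommand{\tH}{\widetilde H}
\newcommand{\tM}{\widetilde M}\newcommand{\tP}{\widetilde P}
\newcommand{\tQ}{\widetilde Q}\newcommand{\tL}{\widetilde L}
\newcommand{\g}{\mathfrak g}\newcommand{\h}{\mathfrak h}
\newcommand{\s}{\mathfrak s}\newcommand{\n}{\mathfrak n}
\newcommand{\fk}{\mathfrak k}\newcommand{\fu}{\mathfrak u}
\newcommand{\bb}{\bar{\mathfrak b}}
\newcommand{\X}{\mathcal X}\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}\newcommand{\D}{\mathcal D}
\newcommand{\N}{\mathbb N}\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\fp}{fp}\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\ad}{ad}
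\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{A local twisted trace formula for spherical varieties:\\ the geometric side}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We establish the geometric expansion of the local twisted trace formula for every connected unimodular spherical subgroup of a reductive $p$-adic group. Beuzart-Plessis and Wan obtained such an expansion, up to a rapidly decreasing error, for Whittaker inductions of coregular symmetric pairs. Without coregularity their main term can diverge. It has to be replaced by a finite part and completed by weighted orbital integrals along singular conjugacy classes, which we determine. For compactly supported test functions our formula has no error term. As a special case, their theorem extends to Whittaker inductions of all symmetric pairs and to all sufficiently deep truncation parameters.
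\end{abstract}

\section{Introduction}

Let $F$ be a finite extension of $\mathbb Q_p$, with residue field of order $q$. Consider a connected reductive group $G$ over $F$, a twisted space $\tG$ under $G$ whose outer automorphism has finite order, and a connected unimodular subgroup $H\subset G$. Let $\tH=H\gamma_0$, where $\gamma_0\in\tG(F)$ normalizes $H$, and let $\xi$ be a smooth unitary character of the twisted space $\tH(F)$. The untwisted case is $\tG=G$, $\tH=H$. Put $\X=H(F)\backslash G(F)$. A function $f\in C_c^\infty(\tG(F))$ acts on $L^2(\X,\xi)$ through the kernel
$$K_f(x,y)=\int_{\tH(F)}f(x^{-1}hy)\xi(h)\,dh .$$
The geometric side of the local trace formula should express a truncated integral of $K_f(x,x)$ through weighted orbital integrals of $f$.

In the group case this was done by Arthur \cite{A} and, with a twist, by Waldspurger \cite{MW}. Beuzart-Plessis and Wan \cite[Theorems 1.2 and 6.5]{BW} treated Whittaker inductions of \emph{coregular} symmetric pairs. They attach a truncated integral $I_Y(f)$ to a point $Y$ of a Weyl chamber, and define an integral $J_Y(f)$ of weighted orbital integrals. They prove that $I_Y(f)-J_Y(f)=O(\|Y\|^{-k})$ for all $k$, as long as the depth $d(Y)=\min_\alpha\alpha(Y)$ exceeds $\epsilon\|Y\|$. Coregularity is what makes $J_Y(f)$ converge. It excludes $\mathrm{SO}_n\backslash \mathrm{GL}_n$, $\mathrm{GL}_n\times \mathrm{GL}_n\backslash \mathrm{GL}_{2n}$ and the Gross--Prasad varieties.

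Outside the coregular case, expansions are known for strongly cuspidal $f$ on particular models, beginning with \cite{Wal}, and Wan \cite{Wan} has conjectured their general form. For arbitrary test functions the closest work is that of Sparling, on Lie algebras. For the split torus in $\mathrm{SL}_2$ he found a weighted nilpotent term by truncating a second time, near the nilpotent cone \cite{S1}. In \cite{S2} he constructs charts made of Jacobi matrices in order to do the same for split symmetric pairs of equal rank, and leaves the expansion itself to later work.

In this paper we prove the expansion for all spherical $H$ and all $f$. We use Sparling's idea of a second truncation, and Jacobi matrices reappear in our weights in the symmetric case. The shape of our weighted orbital integrals is modelled on \cite{BW}.

\subsection{Main results}

From now on $H$ is spherical, that is, it has an open orbit on the flag variety of $G$ over $\overline F$. Gothic letters denote the $F$-points of Lie algebras. We write $\gamma^g=g^{-1}\gamma g$, and similarly for vectors and subsets. We fix a faithful representation $\tG\subset \mathrm{GL}(V)$ (see \S\ref{s:groups}). For $X\in\g$ we let $|X|$ be the largest absolute value of an eigenvalue of $X$ on $V$.

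\subsubsection{Critical conjugacy classes}

For semisimple $t\in\tH(F)$, let $G_t$ and $H_t$ be the connected centralizers. Let $\s_t$ be the intersection of $\h$ with the center of $\g_t$, and put $D^{\tH}(t)=|\det(1-\Ad t)_{\h/\h_t}|$. We call $t$ \emph{critical} if $G_t$ is quasi-split and $\dim\h_t/\s_t$ is the dimension of a maximal unipotent subgroup of $G_t$. Apart from ellipticity, these are the conditions that define the support of the geometric multiplicity in \cite{Wan}.

Let $\Gamma_j$ be the set of $H(F)$-conjugacy classes of critical elements with $\dim\s_t=j$. It carries a natural measure (\S\ref{s:descent}).

\subsubsection{Truncations and finite parts}

A \emph{truncation} is a sequence $(\kappa_n)_{n\in\N}$ of characteristic functions of compact subsets of $\X$, all invariant under one compact open subgroup $K\subset G(F)$, which form a semi-algebraic family (\S\ref{s:def}). For instance one can take the images of the balls $\|g^{\pm1}\|\le q^n$. We put
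$$I_n(f)=\int_\X K_f(x,x)\kappa_n(x)\,dx .$$

A \emph{quasi-polynomial} on a lattice is a function that is polynomial on each coset of a sublattice of finite index. If a sequence $W(m)$ differs by $o(1)$ from a quasi-polynomial $P(m)$, its \emph{finite part} is $\fp_mW=P(0)$.

For $m$ large, let $\U_i(m)$ be the set of all $te^X$, where $t\in\tH(F)$ is semisimple, $\dim\s_t=i$, $X\in\h_t$ and $|X|\le q^{-m}$. We set
$$\int^*_{\Gamma_j}\varphi(t)\,dt=\fp_{m_0}\cdots\fp_{m_{j-1}}\int_{\Gamma_j\setminus\bigcup_{i<j}\U_i(m_i)}\varphi(t)\,dt .$$
The innermost finite part is taken first. So only those values matter for which each $m_i$ is large compared with the preceding ones.

\subsubsection{The geometric expansion}

Let $t$ be critical, and let $B=TN$ be a suitable Borel subgroup of $G_t$. In \S\ref{s:weights} we define weights $v_n(x,Z)$, for $x\in G(F)$ and regular $Z\in\n$, by explicit integrals of $\kappa_n$ along orbits of the torus $T$. They are quasi-polynomials in $n$ and grow logarithmically in $Z$. They define an absolutely convergent weighted orbital integral
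\begin{equation}\label{eq:woi}
J_n(t,f)=\int_{B(F)\backslash G(F)}\int_{\n}f(x^{-1}te^Zx)\,v_n(x,Z)\,dZ\,dx
\end{equation}
over the regular conjugacy classes whose semisimple part is conjugate to $t$.

\begin{thm}\label{thm:A}
Let $H$ be spherical and let $(\kappa_n)$ be a truncation.
\begin{enumerate}
\item For every $f\in C_c^\infty(\tG(F))$ all the finite parts in
\begin{equation}\label{eq:J}
J_n(f)=\sum_{j\geq 0}\int^*_{\Gamma_j}D^{\tH}(t)\,\xi(t)\,J_n(t,f)\,dt
\end{equation}
exist, $J_n(f)$ is a quasi-polynomial in $n$, and $I_n(f)=J_n(f)$ for all large $n$.
\item Suppose that $L^2(\X)$ is tempered. Then $J_n$ extends continuously to the Harish-Chandra Schwartz space $\mathcal C(\tG(F))$. For $f$ in this space, $I_n(f)-J_n(f)=O(n^{-k})$ for all $k$.
\end{enumerate}
\end{thm}

\subsubsection{Whittaker induction of symmetric pairs}

Let $(\tG,\tH,\xi)$ be the Whittaker induction of a twisted symmetric pair as in \cite[\S6.1]{BW}, \emph{without the coregularity hypothesis}, and let $I_Y(f)$ be the truncated integral of \cite[\S6.3]{BW}. These notions are recalled in Section \ref{s:sym}. We let $Y$ run over an arbitrary lattice $\Lambda$ of rational points. (The polynomial-exponential functions of \cite{BW} are likewise defined on rational points.)

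\begin{thm}\label{thm:B}
Define $J_Y(f)$ by \eqref{eq:woi} and \eqref{eq:J}, using the weights $v_Y(x,Z)$ of Proposition \ref{prop:symweight}.
\begin{enumerate}
\item For $f\in C_c^\infty(\tG(F))$ the function $Y\mapsto J_Y(f)$ is a quasi-polynomial on $\Lambda$, and there is a constant $C_f$ such that
$$I_Y(f)=J_Y(f)\qquad\text{whenever }d(Y)\ge C_f .$$
\item Suppose that $L^2(\X)$ is tempered. Then $J_Y$ extends continuously to $\mathcal C(\tG(F))$. For $f$ in this space there is $e$ such that $|I_Y(f)-J_Y(f)|\ll_k\|Y\|^e\,d(Y)^{-k}$ for all $k$ and $d(Y)\geq1$.
\end{enumerate}
\end{thm}

The weights $v_Y$ come from integrals over Arthur's convex hulls. In the coregular case $J_Y(f)$ is the expression of \cite{BW} (Remark \ref{rmk:coreg}). So Theorem \ref{thm:B} contains their theorem. It removes coregularity and, for compactly supported $f$, both the error term and the condition $d(Y)>\epsilon\|Y\|$. For Schwartz functions we define the geometric side by continuity, and make no claim about its individual terms.

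\subsubsection{An example}

Let $G=\mathrm{PGL}_2$, let $H$ be the diagonal torus and $K=\mathrm{PGL}_2(\mathcal O_F)$. Let $\kappa_n$ describe the points $\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)k$ with $|b|\le q^n$ and $k\in K$. For $f$ invariant under conjugation by $K$ and $n$ large, a direct computation with the standard measures gives
\begin{align*}
I_n(f)={}&\fp_m\int_{|s-1|>q^{-m}}\frac{\xi(s)}{|s-1|}\int_Ff\begin{pmatrix}s&z\\0&1\end{pmatrix}dz\,\frac{ds}{|s|}\\
&+(1-q^{-1})\int_Ff\begin{pmatrix}1&z\\0&1\end{pmatrix}(n+1+\mathrm{val}\,z)\,dz .
\end{align*}
This is the group version of the formula of \cite{S1}. The two terms come from $\Gamma_1$ and $\Gamma_0=\{1\}$. In general neither the finite part nor the singular term can be omitted.

\subsection{Organization of the paper}

Section 2 fixes notation and recalls facts on $p$-adic integrals. Section 3 treats orbits of compact subgroups and semisimple descent. In Section 4 we define the weights and compute the contribution of a thin tube around a singular class, which is the main step. Theorem \ref{thm:A} is proved in Section 5 and Theorem \ref{thm:B} in Section 6.

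\section{Groups, twisted spaces and definable sets}

\subsection{Groups and twisted spaces}\label{s:groups}

We realize $\tG$ as a connected component of an algebraic subgroup of $\mathrm{GL}(V)$ with neutral component $G$. This is possible because $G\rtimes\gamma_0^\Z$ has a central $F$-point outside $G$, by which one can divide. We use the norms on $V$ and $\g$ given by $K$-stable lattices, and put $\sigma(\gamma)=1+\log_q\max(\|\gamma\|,\|\gamma^{-1}\|)$. We fix a nontrivial additive character $\psi$ of $F$.

There are a $\tH$-invariant homomorphism $H\to\mathbb G_a$, with differential $\ell$, and a number $\eta_0>0$ such that
\begin{equation}\label{eq:xi}
\xi(\gamma e^X)=\xi(\gamma)\psi(\ell(X))\qquad(\gamma\in\tH(F),\ X\in\h,\ |X|\le\eta_0).
\end{equation}
Indeed, on the unipotent radical of $H$ the character underlying $\xi$ is the composite of $\psi$ with a unique algebraic homomorphism to $\mathbb G_a$. We extend this homomorphism by zero on a Levi factor. What remains is a smooth character of a reductive group, and in such a group an element $X$ with $|X|$ small is conjugate to a small element. Note that $\ell$ kills semisimple elements. For $x\in\X$ we write $\xi^x,\ell^x$ for the transports of $\xi,\ell$ to $\tH^x(F),\h^x$.

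The measure on $\tH(F)$ is the image of a Haar measure under $h\mapsto h\gamma_0$. Measures on groups and on Lie algebras correspond under the exponential. Let $H'$ be an algebraic subgroup, unimodular or not, of a reductive group $G'$. The set of pairs $(y,X)$, with $y\in H'(F)\backslash G'(F)$ and $X\in\h'^y$, has an invariant measure $dX\,dy$ that depends only on the Haar measure of $G'(F)$. If $K'=\exp\mathfrak L$ is a small compact open subgroup, with $\mathfrak L$ an $\mathcal O_F$-lattice, and $\phi$ is $K'$-invariant, then
\begin{equation}\label{eq:orbit}
\int_{y_0K'}\int_{\h'^y}\phi(X)\,dX\,dy=\frac{\vol(K')}{\vol(\h'^{y_0}\cap\mathfrak L)}\int_{\h'^{y_0}}\phi(X)\,dX .
\end{equation}

\subsection{Definable sets}\label{s:def}

\emph{Definable}, or semi-algebraic, means first-order definable with parameters in the valued field $F$, with a second sort for the value group $\Z$. Compact open subsets of varieties are definable. So are the conditions on $e^X$ used below, since they can be stated through the eigenvalues of $e^X-1$. A \emph{constructible} function is a complex linear combination of products of functions $\alpha$, $q^\alpha$ and $\psi(u)$, where $\alpha$ and $u$ are definable with values in $\Z$ and in $F$. We use three known results.

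\begin{itemize}
\item[(D1)] Definable subsets of $\Z^k$ are Presburger sets, that is, Boolean combinations of affine inequalities and congruences. A definable function $\Z^k\to\Z$ is affine on each piece of a finite Presburger partition, so it grows at most linearly \cite{C}.
\item[(D2)] Given a Presburger family of finite sets, the parameter space has a finite partition into pieces on which their cardinality is a polynomial. Each piece is the intersection of a rational polyhedron with a congruence class \cite{Wo}.
\item[(D3)] An absolutely convergent integral of a constructible function, against an algebraic volume form, is a constructible function of the parameters \cite[\S\S3.1--3.2]{CGH}.
\end{itemize}

A definable map $\Z^k\to F$ has finite image, since infinite definable subsets of $F$ are uncountable. So $\psi$ is not needed for constructible functions on $\Z^k$. Let $\mathcal P$ be the class of constructible functions of polynomial growth on the sets $\N^k$. A function is \emph{negligible in} a variable $m$ if it is bounded by $q^{-\delta m}$ times a polynomial in all the variables, for some $\delta>0$.

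\begin{lem}\label{lem:P}
Let $W(\lambda,n)$ belong to $\mathcal P$. There is a unique function $[W](\lambda,n)$, quasi-polynomial in $n$, such that $W-[W]\to0$ as $n\to\infty$. Its period and degree are bounded independently of $\lambda$, and its coefficients belong to $\mathcal P$. If $W$ is negligible in $\lambda_1$, so are these coefficients.
\end{lem}

\begin{proof}
By (D1), for $n\ge C(1+|\lambda|)$ in a fixed class modulo a suitable integer, $W$ is a finite sum $\sum c_{i,\beta}(\lambda)n^iq^{\beta n}$ with $\beta\in\mathbb Q$ and $c_{i,\beta}$ constructible. Polynomial growth excludes $\beta>0$, and $[W]$ is the sum of the terms with $\beta=0$. We have $c_{i,\beta}\ll q^{O(|\lambda|)}$. So after increasing $C$ we get $|W-[W]|\le1$ in this range, and Lagrange interpolation bounds the $c_{i,0}$ polynomially. For the last assertion, apply this to $q^{\lfloor\delta\lambda_1\rfloor}W$ with $\delta$ rational.
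\end{proof}

In particular, iterated finite parts of functions in $\mathcal P$ exist. For $W(m,n)$ in $\mathcal P$ we put
$$\Pol W=\fp_m[W].$$
This is a quasi-polynomial in $n$. It vanishes if $W$ is negligible in $m$.

\section{Spherical spaces}

\subsection{Orbits of compact subgroups}

\begin{lem}\label{lem:orbits}
Let $\mathbf Z$ be a homogeneous spherical variety under a connected reductive group $G'$ over $F$, and let $K'\subset G'(F)$ be a compact open subgroup. There is a definable map $\lambda:\mathbf Z(F)\to\N^k$ whose nonempty fibers are the $K'$-orbits.

If $(C_n)_{n\in\Z^l}$ is a definable family of compact subsets, then $|\lambda|\ll1+|n|$ on $C_n$. In particular $C_n$ meets polynomially many orbits.
\end{lem}

\begin{proof}
Take a projective toroidal compactification over a finite Galois extension of $F$. Take the closure of $\mathbf Z$ in its Weil restriction, and resolve singularities equivariantly. We obtain a smooth projective compactification $\overline{\mathbf Z}$ over $F$, which is toroidal because it dominates a toroidal one. Its boundary $D$ therefore has simple normal crossings, and $\mathrm{Lie}(G')$ generates the logarithmic tangent bundle (\cite[\S2]{BB}, \cite[\S2.1]{Br}).

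Let $z_0\in\overline{\mathbf Z}(F)$. The components of $D$ through $z_0$ form a finite Galois set, which corresponds to an \'etale $F$-algebra $E$. Choose local coordinates $(\zeta,y)$ at $z_0$, where $\zeta$ is $E$-valued and its components are equations of those of $D$. The map
$$(z,g)\mapsto\bigl(\zeta(zg)/\zeta(z),\,y(zg)\bigr)$$
is regular near $(z_0,1)$. Its differential in $g$ at that point is the map from $\mathrm{Lie}(G')$ to the logarithmic tangent space, so it is onto. The implicit function theorem gives a compact open neighborhood of $z_0$ and an open subgroup $E_1\subset\mathcal O_E^\times$ with the following property: two points of $\mathbf Z(F)$ in this neighborhood lie in the same $K'$-orbit as soon as their coordinates $\zeta$ agree modulo $E_1$.

Cover $\overline{\mathbf Z}(F)$ by finitely many such neighborhoods. Record for each point the first neighborhood containing it, and $\zeta$ modulo $E_1$. This gives a definable map to some $\N^k$ whose fibers are contained in orbits. Let $\lambda(z)$ be its lexicographically smallest value on $zK'$. Finally, $\max_{C_n}|\lambda|$ is a definable function of $n$, so (D1) applies.
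\end{proof}

\subsection{Semisimple descent}\label{s:descent}

For semisimple $t\in\tH(F)$ put $\X_t=H_t(F)\backslash G_t(F)$.

\begin{lem}\label{lem:ss}
\begin{enumerate}
\item If $h\in\tH(F)$, its semisimple part $h_s$ lies in $\tH(F)$.
\item The semisimple elements of $\tH(F)$ whose eigenvalues and inverse eigenvalues are bounded by a given constant are $H(F)$-conjugate into a compact set of semisimple elements.
\item The subgroup $H_t$ is spherical in $G_t$, and $\X_t\to\X$ is proper.
\end{enumerate}
\end{lem}

\begin{proof}
Let $H^+$ be the Zariski closure of the group generated by $\tH$. The group $N_G(H)/H$ is diagonalizable \cite{BrP}, so the unipotent elements of $H^+$ lie in $H$. This gives (1).

Semisimple elements are $H(F)$-conjugate into a fixed Levi factor of $H^+$, and this factor meets $\tH$ in a reductive twisted space. They are therefore conjugate into one of finitely many sets $\gamma S(F)$, where $\gamma$ is semisimple and $S$ is a torus commuting with $\gamma$. This gives (2).

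For (3), let $y$ be a fixed point of the automorphism $Hg\mapsto Hg^t$ of $H\backslash G$. As $t$ is semisimple, the fixed vectors in the tangent space $y\g$ are $y\g_t$. So every $G_t$-orbit in the fixed locus is open in it, and hence closed in $H\backslash G$. Thus $H_t\backslash G_t\to H\backslash G$ is finite. Now choose a Borel subgroup $B_1$ of $G_{\overline F}$ normalized by $t$. It has finitely many orbits on $H\backslash G$, so one of them contains a dense open part of $H\backslash HG_t$. At a point $y$ of that part $y\g_t\subset y\mathfrak b_1$. Taking fixed vectors gives $y\g_t=y(\mathfrak b_1\cap\g_t)$. So a connected solvable subgroup of $G_t$ has an open orbit.
\end{proof}

Fix $t$, and let $\eta\le\eta_0$ be small in terms of $t$. Let $X\in\g_t$ with $|X|\le\eta$, and let $g\in G(F)$. One recovers $t^g$ from $(te^X)^g$ by applying the locally constant function that sends each eigenvalue to the nearest eigenvalue of $t$. So $t^g$ is a polynomial in $(te^X)^g$, and depends continuously on it. We deduce:
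\begin{itemize}
\item[(a)] Whatever commutes with $te^X$ commutes with $t$ and $X$. If $(te^X)^g=te^{X'}$, with $X'$ as $X$, then $t^g=t$.
\item[(b)] If $(te^X)^g$ stays in a compact set, so do $t^g$ and $X^g$. In particular $g$ stays in a compact subset of $G_t(F)\backslash G(F)$.
\end{itemize}

Let $\V(t,\eta)$ be the set of $H(F)$-conjugates of the elements $te^X$ with $X\in\h_t$ and $|X|\le\eta$. The map $(h,X)\mapsto(te^X)^h$ is a submersion with Jacobian $D^{\tH}(t)$. For an invariant set $\mathcal E\subset\tH(F)$, let $I_n(f;\mathcal E)$ be the integral obtained from $I_n(f)$ by restricting $h$ to $\mathcal E$. If $\mathcal E\subset\V(t,\eta)$, then (a) and \eqref{eq:xi} give
\begin{equation}\label{eq:descent}
I_n(f;\mathcal E)=\frac{D^{\tH}(t)\xi(t)}{z_t}\int_{H_t(F)\backslash G(F)}\int_{\substack{X\in\h_t,\ |X|\le\eta\\ te^X\in\mathcal E}}\kappa_n(x)f((te^X)^x)\psi(\ell(X))\,dX\,dx,
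\end{equation}
where $z_t=[Z_H(t)(F):H_t(F)]$.

A \emph{domain} is a definable, open, closed and invariant subset of $\tH(F)$ which contains $h$ if and only if it contains $h_s$, and on which the eigenvalues of $h^{\pm1}$ are bounded. Each $\V(t,\eta)$ is a domain. It is closed by the continuity noted above, because the class of $t$ is closed. For any domain $\D$ we have:
\begin{itemize}
\item[(c)] $\one_\D(te^{X'+X})=\one_\D(te^{X'})$ for all $X'\in\s_t$ with $|X'|\le\eta$ and all $X\in\h_t$ with $|X|$ small enough.
\end{itemize}
To see this, replace $X$ by its semisimple part and conjugate it into the Lie algebra of one of finitely many maximal tori of $H_t$. There $|\cdot|$ is a norm, and $\one_\D$ is uniformly locally constant on compact sets. By (c) and Lemma \ref{lem:ss}(2), every domain $\D$ is a finite disjoint union of domains, each contained in some $\V(t,\eta)$ with $t\in\D$.

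Put $|X|_{\s_t}=\min_{X'\in\s_t}|X-X'|$ for $X\in\g_t$.

\begin{lem}\label{lem:tube}
Let $X\in\h_t$, $|X|\le\eta$ and $q^{-m}\le\eta$. If $j<\dim\s_t$, then $te^X\notin\U_j(m)$. If $j=\dim\s_t$, then $te^X\in\U_j(m)$ if and only if $|X|_{\s_t}\le q^{-m}$.
\end{lem}

\begin{proof}
Suppose that $te^X=t'e^{X''}$ as in the definition of $\U_j(m)$. By (a), $X''$ commutes with $t$ and $X$. So $t'=te^{X'}$, where $X'=X-X''\in\h_t$ is semisimple and $|X'|\le\eta$. Then $\g_{t'}$ is the centralizer of $X'$ in $\g_t$, and $\s_{t'}\supset\s_t+FX'$. Hence $\dim\s_{t'}\ge\dim\s_t$, with equality exactly when $X'\in\s_t$. Both assertions follow.
\end{proof}

The same argument shows that the points of $\Gamma_j$ near a point $t$ of $\Gamma_j$ are the classes of the $te^{X'}$ with $X'\in\s_t$. These elements have the same connected centralizers as $t$. Fix Haar measures on the spaces $\s_t$, compatibly with conjugation. Near $t$, we give $\Gamma_j$ the image of $z_t^{-1}dX'$. By (a) these local measures agree on overlaps.

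\section{Harmonic analysis near singular conjugacy classes}

In this section we fix a truncation and a semisimple $t\in\tH(F)$. Write $\s=\s_t$ and $\g_t=\s\oplus\g'$, with $\g'$ an ideal. For $y\in\X_t$ put $\fk_y=\h_t^y\cap\g'$. We have $|X|\ll|X|_\s$ on $\g'$, as one sees on a Cartan subalgebra over $\overline F$.

Call a subspace of $\g'$ \emph{nil} if all its elements are nilpotent. By Lemma \ref{lem:ss}(3), $\dim\fk_y$ is at least the dimension of a maximal unipotent subgroup of $G_t$. Hence:
\begin{itemize}
\item[(N)] A nil limit of the subalgebras $\fk_y$ in the Grassmannian is the nilradical of a Borel subalgebra defined over $F$. Such a limit can exist only if $t$ is critical.
\end{itemize}

\begin{lem}\label{lem:small}
Consider a compact set of subspaces $\fk\subset\g'$, none of which is nil, and a lattice $\mathfrak L\subset\g'$. There is $\delta>0$ such that the proportion of the $X\in\fk\cap\mathfrak L$ with $|X|_\s\le q^{-m}$ is $O(q^{-\delta m})$, uniformly in $\fk$.
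\end{lem}

\begin{proof}
By compactness, one of the non-leading coefficients of the characteristic polynomial has supremum at least $c>0$ on $\fk\cap\mathfrak L$, with $c$ independent of $\fk$. On the set in question this coefficient is $O(q^{-m})$. Now use the standard bound $\vol\{|P|\le\varepsilon\sup|P|\}\ll\varepsilon^\delta$ for polynomials $P$ on $\mathcal O_F^k$, whose constants depend only on $F$, $k$ and $\deg P$.
\end{proof}

\subsection{The weight $v_n(x,Z)$}\label{s:weights}

Assume that $t$ is critical. Choose a Borel subgroup $\bar B$ of $G_t$, defined over $F$, with $\h_t+\bb=\g_t$. Let $\bar N$ be its unipotent radical. Call a subalgebra $\fk\subset\g'$ \emph{transversal} if $\fk\oplus\bb=\g_t$. The subalgebra $\fk_1$ attached to the base point is transversal.

We single out a maximal torus by the method of the local structure theorem \cite{BLV}. For transversal $\fk$, let $\nu_\fk$ be the linear form on $\g_t$ that equals $\tr\ad_\fk$ on $\fk$ and $\tr\ad_{\g_t/\bb}$ on $\bb$. This character of $\bb$ is regular. So $\bar N$ acts simply transitively on its extensions to $\g_t$, and their stabilizers in $\bar B$ are the maximal tori. Let $T$ be the stabilizer of $\nu_{\fk_1}$, and let $B=TN$ be opposite to $\bar B$. Then $\nu_\n=\nu_{\fk_1}$, since both are fixed by $T$.

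Let $\bar n(\fk)\in\bar N$ be the element that carries $\nu_\n$ to $\nu_\fk$. It is continuous in $\fk$, and $\bar n(\fk^u)=\bar n(\fk)u$ for $u\in\bar N$. Put
$$A=\X_t\cap(H_t\backslash H_tT).$$
This is a finite union of $T(F)$-orbits. It consists of those $y$ for which $\fk_y$ is transversal and $\bar n(\fk_y)=1$. The set of all $y$ with $\fk_y$ transversal is $A\bar N(F)\simeq A\times\bar N(F)$.

For $a\in A$ let $\tau_a:\n\to\fk_a$ be the isomorphism with $\tau_aZ\in Z+\bb$. Define
$$A_\epsilon=\{a\in A:\|\tau_a-1\|\le\epsilon\},\qquad
\Phi_m(a,Z)=\psi(\ell^a(\tau_aZ))\,\one\bigl[\,|\tau_aZ|_\s\le q^{-m}\bigr].$$
We have $\Phi_m(ac,Z^c)=\Phi_m(a,Z)$ for $c\in T(F)$. The set $A_\epsilon$ is closed in $\X_t$, because a limit of graphs of bounded maps is transversal.

Choose Haar measures on $\mathfrak t/\s$, $\n$ and $\bar\n$, and give $\g_t$ their product with the measure on $\s$. They determine a measure $da$ on $A$, and the measure in \eqref{eq:woi}. Let $\n_1\subset\n$ be the sum of the simple root spaces of $T$, and let $Z_1=\sum_\alpha Z_\alpha$ be the component of $Z$ in $\n_1$. Thus $Z$ is regular if and only if all $Z_\alpha$ are nonzero. In that case we put $\sigma_1(Z)=1+\sum_\alpha|\log_q\|Z_\alpha\||$.

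For $x\in G(F)$, regular $Z$ and small $\epsilon$ we define
\begin{equation}\label{eq:weight}
w_{x,Z}(m,n)=\int_{A_\epsilon}\kappa_n(ax)\,\Phi_m(a,Z_1)\,da,\qquad v_n(x,Z)=(\Pol w_{x,Z})(n).
\end{equation}
By Lemma \ref{lem:ss}(3), the function $a\mapsto\kappa_n(ax)$ has compact support in $A_\epsilon$. By Lemma \ref{lem:orbits}, applied to $T$, the volume of this support grows polynomially. So $w_{x,Z}\in\mathcal P$ by (D3). When $t$ is regular in $\tG$, the integral is simply $\int_A\kappa_n(ax)\,da$.

For a linear map $\tau:\n\to\g'$ close to the inclusion, put
$$\Psi_\tau(Z_1,X)=\mathrm{pr}\bigl(e^{\ad\tau X}\tau Z_1\bigr),$$
where $\mathrm{pr}$ is the projection to $\n$ along $\bb$. Here $Z_1\in\n_1$ is regular and $X$ lies in a given compact open subset of $\n$. The $N(F)$-orbit of $Z_1$ is $Z_1+[\n,\n]$. So for $\tau=1$, where $X$ may be arbitrary, $\Psi_1$ is a submersion onto the set $\n_{\rm reg}$ of regular elements.

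\begin{lem}\label{lem:annulus}
There is $\epsilon_0>0$ such that, for $0<\epsilon\le\epsilon_0$, no limit of the subspaces $\tau_a(\n_1)$ with $a\in A_{\epsilon_0}\setminus A_\epsilon$ is nil.
\end{lem}

\begin{proof}
Fix a regular $Z_1$. Choose $\epsilon_0<1$ so that $\Psi_\tau$ is a submersion at $(Z_1,0)$ whenever $\|\tau-1\|\le\epsilon_0$. Let $\tau$ be a limit of maps $\tau_a$ as in the statement. Then $\fk=\tau(\n)$ is a transversal subalgebra, $\bar n(\fk)=1$ and $\fk\ne\n$. If $\tau(\n_1)$ were nil, then an open subset of $\fk$ would consist of nilpotent elements, so $\fk$ would be nil. By (N) and transversality $\fk=\n^u$ with $u\in\bar N$. Then $u=\bar n(\fk)=1$, a contradiction.
\end{proof}

\begin{prop}\label{prop:weight}
The weight $v_n$ does not depend on $\epsilon\le\epsilon_0$, and $v_n(bx,Z)=v_n(x,Z^b)$ for $b\in B(F)$. For $x$ in a compact set it has bounded period and degree, and $|v_n(x,Z)|\ll(n+\sigma_1(Z))^e$ for some $e$. In particular \eqref{eq:woi} converges absolutely.
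\end{prop}

\begin{proof}
Let $T_0\subset T(F)\cap xKx^{-1}$ be a compact open subgroup preserving the norm. Then $w_{x,Z}$ depends only on $xK$ and on the $T_0$-orbit of $Z_1$, which is open in $\n_1$. Average over this orbit. Lemmas \ref{lem:small} and \ref{lem:annulus} show that the contribution of $A_{\epsilon_0}\setminus A_\epsilon$ is negligible in $m$. This proves the independence of $\epsilon$. It also allows us to replace $A_\epsilon$ by any definable $T_0$-stable set lying between $A_\epsilon$ and $A_{\epsilon_0}$.

Equivariance under $T(F)$ now follows by translating $a$. Next let $u=e^X\in N(F)$. The element $e^{\tau_aX}$ fixes $a$, and it tends to $u$ as $\tau_a\to1$. So $\kappa_n(aux)=\kappa_n(ax)$ on $A_\epsilon$ for small $\epsilon$. As $(Z^u)_1=Z_1$, we get equivariance under $N(F)$.

Parametrize the $T_0$-orbits of regular elements of $\n_1$ by Lemma \ref{lem:orbits}, so that $|\lambda|\ll\sigma_1(Z)$. Then $w$ belongs to $\mathcal P$ as a function of $(\lambda,m,n)$, and Lemma \ref{lem:P} gives the bounds. Convergence follows from (b) and the local integrability of the powers of $\sigma_1$.
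\end{proof}

\subsection{The contribution of a thin tube}

\begin{prop}\label{prop:tube}
Let $t$ be semisimple, $g\in G(F)$ and $\phi\in C_c^\infty(\g')$. The function
$$W(m,n)=\int_{\X_t}\int_{\fk_y}\kappa_n(yg)\,\phi(X)\,\psi(\ell^y(X))\,\one\bigl[\,|X|_\s\le q^{-m}\bigr]\,dX\,dy$$
belongs to $\mathcal P$. If $t$ is not critical, then $\Pol W=0$. If $t$ is critical, then
$$(\Pol W)(n)=\int_{B(F)\backslash G_t(F)}\int_\n\phi(Z^x)\,v_n(xg,Z)\,dZ\,dx .$$
In particular $J_n(t,f)$ does not depend on the choice of $\bar B$.
\end{prop}

\begin{proof}
\emph{Step 1: away from the nil subalgebras.} Fix a small compact open subgroup of $G_t(F)$. By Lemmas \ref{lem:orbits} and \ref{lem:ss}(3), the support of $y\mapsto\kappa_n(yg)$ meets polynomially many of its orbits. By \eqref{eq:orbit} each orbit contributes $O(1)$, so $W\in\mathcal P$.

Let $\mathcal E\subset\X_t$ be such that no limit of the $\fk_y$ with $y\in\mathcal E$ is nil. By \eqref{eq:orbit} and Lemma \ref{lem:small}, the absolute integral over each orbit that meets $\mathcal E$ is $O(q^{-\delta m})$. So the contribution of $\mathcal E$ is negligible in $m$. By (N), this settles the case where $t$ is not critical.

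\emph{Step 2: near the nil subalgebras.} Let $t$ be critical. Choose a set of representatives $\Sigma=\bigsqcup_i\omega_ig_i$ for $B(F)\backslash G_t(F)$, with finitely many $g_i\in G_t(F)$ and compact open sets $\omega_i\subset\bar N(F)$. For $a\in A_\epsilon$ and $x\in\Sigma$, the subalgebra $\fk_{ax}$ is within $O(\epsilon)$ of $\n^x$. So for small $\epsilon$ the sets $A_\epsilon\omega_ig_i$ are disjoint.

Suppose that $\fk_y$ tends to a nil subalgebra along a sequence of points $y$. By (N) the limit is $\n^{ug_i}$ with $u\in\omega_i$. Eventually $\fk_{yg_i^{-1}}$ is transversal, so $y=a_yu_yg_i$ with $a_y\in A$ and $u_y\in\bar N(F)$. The continuity of $\bar n(\cdot)$ gives $u_y\to u$, and then $\tau_{a_y}\to1$. So eventually $y\in A_\epsilon\Sigma$. By Step 1, the complement of $A_\epsilon\Sigma$ is negligible.

On $A_\epsilon\Sigma$ use the coordinates $y=ax$ and $X=(\tau_aZ)^x$. The measure is $da\,dx\,dZ$, because $\tau_a$ induces the identity of $\g_t/\bb$. For small $\epsilon$ we have $\phi((\tau_aZ)^x)=\phi(Z^x)$ for all $a,x,Z$. So up to a negligible function, $W$ is the integral over $x\in\Sigma$ of
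$$W_x(\varphi)=\int_{A_\epsilon}\kappa_n(axg)\int_\n\varphi(Z)\Phi_m(a,Z)\,dZ\,da,\qquad\text{where }\varphi(Z)=\phi(Z^x).$$
This integral over $\Sigma$ is a finite sum. It remains to prove that
\begin{equation}\label{eq:goal}
\Pol W_x(\varphi)=\int_\n\varphi(Z)\,v_n(xg,Z)\,dZ\qquad\text{for all }\varphi\in C_c^\infty(\n).
\end{equation}
By Lemmas \ref{lem:small} and \ref{lem:annulus}, the left side does not depend on $\epsilon\le\epsilon_0$.

\emph{Step 3: regular support.} Let $\varphi\in C_c^\infty(\n_{\rm reg})$. Write $\varphi\,dZ$ as the image under $\Psi_1$ of a locally constant, compactly supported density $\mu$. The map $(\tau,Z_1,X)\mapsto(\tau,\Psi_\tau(Z_1,X))$ is a submersion near $\{1\}\times\mathrm{Supp}\,\mu$, and submersions preserve such densities. So the image of $\mu$ under $\Psi_\tau$ is still $\varphi\,dZ$ for $\tau$ near $1$.

Now $\tau_a\Psi_{\tau_a}(Z_1,X)$ is conjugate to $\tau_aZ_1$ under $H_t^a(F)$. For small $\epsilon$ and $a\in A_\epsilon$ this gives
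$$\int_\n\varphi(Z)\Phi_m(a,Z)\,dZ=\int\Phi_m(a,Z_1)\,d\mu(Z_1,X)=\int_\n\varphi(Z)\Phi_m(a,Z_1)\,dZ .$$
Thus $W_x(\varphi)=\int\varphi(Z)w_{xg,Z}\,dZ$. This integral is a finite sum, and \eqref{eq:goal} follows.

\emph{Step 4: general support.} Let $\varphi_k$ be the restriction of $\varphi$ to the set $\sigma_1>k$. The measure of its support decays exponentially in $k$. So $W_x(\varphi_k)$, as a function of $(k,m,n)$, lies in $\mathcal P$ and is negligible in $k$. By Lemma \ref{lem:P}, applied twice, $\Pol W_x(\varphi_k)\to0$ as $k\to\infty$. The right side of \eqref{eq:goal} for $\varphi_k$ also tends to $0$, by Proposition \ref{prop:weight}. Since Step 3 applies to $\varphi-\varphi_k$, we are done.
\end{proof}

\section{The geometric expansion}

Let $f\in C_c^\infty(\tG(F))$ be bi-invariant under a small subgroup $K'=\exp\mathfrak L\subset K$. Let $\mathfrak o$ be the largest fractional ideal contained in $\ker\psi$. Call $x\in\X$ \emph{good} if $\ell^x(\h^x\cap\mathfrak L)\subset\mathfrak o$. Put $\mu_f(x)=K_f(x,x)\vol(xK')$. By \eqref{eq:xi}, $\mu_f(x)=0$ unless $x$ is good. For good $x$ we have
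\begin{equation}\label{eq:mu}
\mu_f(x)=c_{K'}\sum_{h\in\tH^x(F)/(H^x(F)\cap K')}f(h)\xi^x(h),
\end{equation}
with $c_{K'}$ independent of $x$. Distinct terms of the sum lie in distinct cosets $hK'$. The same formula, applied to $|f|$ and $\xi=1$, shows that each $K'$-orbit contributes $O(1)$ to $I_n(f;\mathcal E)$. So $I_n(f;\mathcal E)$ grows polynomially in $n$, uniformly in $\mathcal E$.

\subsection{The asymptotic expansion}

\begin{prop}\label{prop:asym}
The finite parts in \eqref{eq:J} exist, and $J_n(f)$ is the quasi-polynomial $[I_n(f)]$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:ss}(2), some finite union $\D_0$ of sets $\V(t,\eta)$ contains every element of $\tH(F)$ that has the same eigenvalues as an element of $\mathrm{Supp}f$. On $\D_0$ the character $\xi$ is constructible, by \eqref{eq:xi}. Put $\D_{j+1}=\D_j\setminus\U_j(m_j)$. Each $h$ lies in $\U_j(m)$ for $j=\dim\s_{h_s}$ and all $m$. Hence
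\begin{equation}\label{eq:split}
I_n(f)=\sum_jW_j,\qquad W_j(m_0,\dots,m_j,n)=I_n\bigl(f;\D_j\cap\U_j(m_j)\bigr).
\end{equation}
By (D3), each $W_j$ belongs to $\mathcal P$.

Suppose that each $m_i$ is large enough in terms of the preceding ones. We claim that $\D_j$ is a domain, and that
\begin{equation}\label{eq:claim}
\fp_{m_j}[W_j]=\int_{\Gamma_j\cap\D_j}D^{\tH}(t)\xi(t)J_n(t,f)\,dt .
\end{equation}
Assume inductively that $\D_j$ is a domain. Split it into domains $\mathcal W\subset\V(t,\eta)$ with $t\in\D_j$. For these $t$ we have $\dim\s_t\ge j$. Let $m$ be large. By Lemma \ref{lem:tube}, $\mathcal W\cap\U_j(m)$ is a domain, and it is empty if $\dim\s_t>j$. So $\D_{j+1}$ is a domain.

Suppose that $\dim\s_t=j$, and use the notation of Section 4. Let $\omega$ be the compact open set of those $X'\in\s$ with $|X'|\le\eta$ and $te^{X'}\in\mathcal W$. Take $\mathcal E=\mathcal W\cap\U_j(m)$ in \eqref{eq:descent}. By Lemma \ref{lem:tube} and (c), the inner integral is over the elements $X'+X$ with $X'\in\omega$, $X\in\fk_1$ and $|X|_\s\le q^{-m}$. So the double integral in \eqref{eq:descent} is the integral over $g\in G_t(F)\backslash G(F)$ of the function $W$ of Proposition \ref{prop:tube}, formed with
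$$\phi(X)=\one[\,|X|\le\eta\,]\int_\omega f\bigl((te^{X'+X})^g\bigr)\,dX' .$$
By (b), the integral over $g$ is a finite sum, over a set that does not depend on $m$ and $n$. Proposition \ref{prop:tube} shows that the contribution of $\mathcal W$ to $\fp_{m_j}[W_j]$ is zero if $t$ is not critical. If $t$ is critical, it is
$$z_t^{-1}D^{\tH}(t)\xi(t)\int_\omega J_n(te^{X'},f)\,dX' .$$
In both cases this is the integral over $\Gamma_j\cap\mathcal W$, which proves \eqref{eq:claim}.

Note that $J_n(t,f)=0$ for $t\notin\D_0$. By Lemma \ref{lem:P}, the left side of \eqref{eq:claim} has iterated finite parts in $m_{j-1},\dots,m_0$. So the $j$-th term of \eqref{eq:J} exists and equals $\fp_{m_0}\cdots\fp_{m_j}[W_j]$. Now apply $[\,\cdot\,]$ to \eqref{eq:split}, followed by all the finite parts in decreasing order of the index. The left side does not depend on the $m_i$, so the proposition follows.
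\end{proof}

\subsection{Vanishing of the error term}

We allow several parameters, for use in Section 6.

\begin{prop}\label{prop:exact}
Let $\kappa_{Y,R}$, for $Y\in\Z^k$ and integers $R\ge1$, be a definable family of characteristic functions of compact $K$-invariant subsets of $\X$. Fix $K'$. Let $f$ be $K'$-bi-invariant and supported in $\{\sigma\le R\}$. Then
$$Y\mapsto\int_\X K_f(x,x)\kappa_{Y,R}(x)\,dx$$
is polynomial on each piece of a finite partition of $\Z^k$. Each piece is defined by a congruence and by inequalities $l(Y)\le b_l$ with $|b_l|\le CR$. The degree, the modulus, the finite set of linear forms $l$ and the constant $C$ can be taken independent of $R$ and $f$.
\end{prop}

\begin{proof}
Say that $h\in\tH^x(F)$ and $h'\in\tH^{x'}(F)$ are \emph{matched} if $hK'=h'K'$ and
$$h=(te^X)^g,\qquad h'=(te^{X'})^{g'},\qquad\ell(X-X')\in\mathfrak o,$$
for some representatives $g,g'$ of $x,x'$, some semisimple $t\in\tH(F)$ and some $X,X'\in\h_t$ with $|X|,|X'|\le\eta_0$. In that case $f(h)\xi^x(h)=f(h')\xi^{x'}(h')$.

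Write $x\sim_Rx'$ in two cases. The first is that neither point is good. The second is that both are good, and every element with $\sigma\le R$ of either of $\tH^x(F)$, $\tH^{x'}(F)$ is matched with an element of the other. This relation is definable in $(x,x',R)$. By \eqref{eq:mu}, it implies $\mu_f(x)=\mu_f(x')$.

Fix $R$. Cover the elements of $\tH(F)$ that are $G(F)$-conjugate into $\{\sigma\le R\}$ by finitely many sets $\V(t_i,\eta_i)$. Let $x$ be good, and let $h=(t_ie^X)^g\in\tH^x(F)$ satisfy $\sigma(h)\le R$. By (b), $X^g$ is bounded. As $x$ is good, $\ell(X)=\ell^x(X^g)$ is bounded too. So the triples $(hK',\,i,\,\ell(X)\bmod\mathfrak o)$ lie in a finite set independent of $x$. Two good points that give the same set of triples are related. Hence there is a finite subset of $\X$ such that every point is related to one of its members.

Identify the set of $K'$-orbits with a subset of some $\N^l$ by Lemma \ref{lem:orbits}. Order it first by $|\lambda|$ and then lexicographically. Let $\pi_R(\lambda)$ be the first orbit that contains a point related to a point of $\lambda$. We have just seen that $\pi_R$ has finite image. So $\max|\pi_R|$ is a definable function of $R$, and it is $O(R)$ by (D1). Our integral equals
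$$\sum_{|\lambda'|\ll R}\mu_f(\lambda')\cdot\#\{\lambda:\ \pi_R(\lambda)=\lambda',\ \kappa_{Y,R}(\lambda)=1\}.$$
Apply (D2) to this cardinality, with parameters $(Y,R,\lambda')$. For fixed $R$, take the common refinement over $\lambda'$ of the resulting partitions.
\end{proof}

Take $k=1$. We find that $I_n(f)$ is a quasi-polynomial for $n\ge C'R$, with period, degree and $C'$ independent of $R$ and $f$. By Proposition \ref{prop:asym}, it equals $J_n(f)$ in this range. This proves Theorem \ref{thm:A}(1).

\subsection{Schwartz functions}\label{s:schwartz}

Assume that the representation $\varrho$ of $G(F)$ on $L^2(\X)$ is tempered. For $x=H(F)g_0$ put $x'=H(F)g_0^{\gamma_0}$, and let $K''=K'^{\gamma_0}$. Then $\gamma_0g\in\tH^x(F)K'$ if and only if $x'g\in xK'$. The ratio $\vol(x'K'')/\vol(xK')$ is constant. So \eqref{eq:mu} and the bound of \cite{CHH} for tempered matrix coefficients give, uniformly in $x$,
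$$|\mu_f(x)|\ll\int_{G(F)}|f(\gamma_0g)|\,\frac{\langle\varrho(g)\one_{xK'},\one_{x'K''}\rangle}{\vol(x'K'')}\,dg\ll\int_{G(F)}|f(\gamma_0g)|\,\Xi(g)\,dg .$$

Let $f\in\mathcal C(\tG(F))$ be $K'$-bi-invariant, and let $f_R$ be its restriction to $\{\sigma=R\}$. By the last bound and Lemma \ref{lem:orbits}, for every $k$ there is a continuous seminorm $p_k$ such that
$$|I_n(f_R)|\le p_k(f)\,R^{-k}(n+R)^e .$$
The quasi-polynomials $J_n(f_R)$ lie in a fixed finite-dimensional, translation-invariant space, and they agree with $I_n(f_R)$ for $n\ge C'R$. Interpolating at finitely many points of size $O(R)$, we get the same bound for $J_n(f_R)$, with a larger $e$ that is still independent of $k$. So $J_n(f)=\sum_RJ_n(f_R)$ defines a continuous extension. In $I_n(f)-J_n(f)$ only the terms with $R>n/C'$ remain. This proves Theorem \ref{thm:A}(2).

\section{Whittaker induction of symmetric pairs}\label{s:sym}

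\subsection{The setup}

Let $\iota$ be an involution of $(G,\tG)$. Let $\tP=\tM U$ be a parabolic subspace that is $\iota$-split, meaning that $\bar P=\iota(P)$ is opposite to $P$, with $\tM=\tP\cap\iota(\tP)$. Let $H_0=(M^\iota)^0$, let $\tH_0$ be a component of $\tM^\iota$ with an $F$-point, and put $\tH=\tH_0U$. We assume that the $M$-orbit of $\ell|_\fu$ is open in $(\fu/[\fu,\fu])^*$ and, if $U\neq1$, that its connected stabilizer is $H_0$. Then $H$ is spherical and unimodular. If $L^2(H_0(F)\backslash M(F))$ is tempered, so is $L^2(\X)$, which is induced from it.

We use the notation of \cite[\S3]{BW}, but drop the index $\iota$ from the spaces $\mathcal A_Q$, the maps $H_Q$ and the sets of roots. Thus $A_{Q,\iota}$ is the maximal split torus in the center of $Q\cap\iota(Q)$ on which $\iota$ is inversion, and $H_Q:G(F)\to\mathcal A_Q$ is defined by the Iwasawa decomposition. Here $K$ is special and in good position relative to $M$. For a $\iota$-split parabolic subspace $\tQ$, let $\phi_{\tQ}$ be the characteristic function of the cone $\{\varpi_\alpha\le0,\ \alpha\in\Delta_{\tQ}\}$.

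Fix a minimal $\iota$-split $P_0\subset\bar P$, as in the proof of \cite[Proposition 6.2]{BW}. The parameter $Y$ lies in a rational lattice $\Lambda\subset\mathcal A_{\tP_0}^{\tG}$, and it has canonical affine projections $Y_{\tQ}\in\mathcal A_{\tQ}$. The truncation function is
$$\kappa_Y(x)=\phi_{\tP_0}(\mathbf H(x)-Y).$$
Here $\mathbf H(umk)\in\mathcal A_{P_0}$ is the value at $m$ of the map of \cite[Proposition 3.11]{BW} for $M^\iota\backslash M$.

We need only the following property of $\mathbf H$, which is contained in \cite[Lemma 3.9 and Proposition 3.11]{BW} and does not involve coregularity. Let $Q\subset Q'\subset\bar P$ be $\iota$-split, and let $x$ stay in a compact subset of $G(F)$. Let $a\in A_{Q,\iota}(F)$ and $a'\in A_{Q',\iota}(F)$ be dominant for $Q\cap M$. If $\alpha(H_Q(a))$ is large enough for all $\alpha\in\Delta_Q^{\bar P}\setminus\Delta_Q^{Q'}$, then
\begin{equation}\label{eq:H}
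\mathbf H(ax)_{Q'}=H_{Q'}(a)+H_{\bar Q'}(x),\qquad\mathbf H(a'ax)=H_Q(a')+\mathbf H(ax).
\end{equation}
By the second identity, $\mathbf H(ax)-H_Q(a)$ is a definable function of $(a,x)$ with finitely many values, where $a$ runs over all elements dominant for $Q\cap M$.

In \cite{BW} one integrates modulo the split center $A_{\tG}(F)$. Equivalently, for a suitable normalization of the measure,
$$I_Y(f)=\int_\X K_f(x,x)\kappa_Y(x)c(x)\,dx,$$
where $c$ restricts $H_{\tG}(x)$ to a fundamental domain for the lattice $H_{\tG}(A_{\tG}(F))$.

\subsection{Truncations}

The support of $\kappa_Yc$ need not be compact. Let $\X_R$ be the set of $x$ such that $\|\ell^x\|\le q^R$ and $\tH^x(F)$ meets $\{\sigma\le R\}$. Put $\kappa_{Y,R}=\kappa_Y\,c\,\one_{\X_R}$. Suppose that $f$ is $K'$-bi-invariant and supported in $\{\sigma\le R\}$, with $R$ large in terms of $K'$. Then $K_f(x,x)$ vanishes outside $\X_R$, so $I_Y(f)$ can be computed with $\kappa_{Y,R}$.

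The next argument is adapted from \cite[Lemma 6.13]{BW}.

\begin{lem}\label{lem:dominant}
Let $Q$ be a $\iota$-split parabolic subgroup of $M$. For dominant $a\in A_{Q,\iota}(F)$, the eigenvalues of $\Ad a$ on $\fu/[\fu,\fu]$ are $O(\|\ell^a|_\fu\|)$.
\end{lem}

\begin{proof}
The set $H_0Q$ is dense in $M$. So finitely many forms $\ell^r|_\fu$, with $r\in Q(F)$, span $(\fu/[\fu,\fu])^*$. Now $ra=a\cdot a^{-1}ra$, and $a^{-1}ra$ stays bounded.
\end{proof}

\begin{lem}
The $\kappa_{Y,R}$ form a definable family of functions with compact support.
\end{lem}

\begin{proof}
We use the weak Cartan decomposition \cite{BO,DS}. Every point of $\X$ can be written $ax$, where $x$ lies in a fixed compact set, $Q\subset\bar P$ is one of finitely many minimal $\iota$-split parabolic subgroups, and $a\in A_{Q,\iota}(F)$ is dominant for $Q\cap M$. Definability follows from \eqref{eq:H}.

Suppose that $\kappa_{Y,R}(ax)=1$. By Lemma \ref{lem:dominant}, all simple roots of $Q$ are bounded below on $H_Q(a)$. Let $\theta$ be the automorphism of $\mathcal A_Q$ induced by $\tG$. As $\kappa_Y(ax)=1$, the sum of each $\theta$-orbit of fundamental weights is bounded above on $H_Q(a)$. So $H_Q(a)$ is bounded modulo $\mathcal A_G$. The condition on $\tH^{ax}$ bounds $(1-\theta)H_G(a)$, and $c$ bounds the $\theta$-invariant part of $H_G(a)$. Hence $a$ stays in a compact set.
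\end{proof}

\subsection{Computation of the weights}

Let $t$ be critical. After conjugation, $t\in\tH_0(F)$. Then $H_t=H_{0,t}U_t$, and we may take $\bar B=\bar B_M\,\iota(U_t)$, where $H_{0,t}\bar B_M$ is open in $M_t$. Over $\overline F$, the group $\bar B_M$ lies in a minimal $\iota$-split parabolic subgroup of $M_t$. The derived group of its $\iota$-stable Levi factor is contained in $H_{0,t}$. Since $\h_t\cap\bb=\s$, this Levi factor is a torus. So $T=\bar B\cap\iota(\bar B)$ is a maximal torus of $G_t$, and $\mathfrak t^\iota=\s$.

The $T$-invariant extension of $\tr\ad_{\g_t/\bb}$ is $\iota$-anti-invariant, so it vanishes on $\h_t$. Moreover $H_t$ is unimodular. Thus $T$ is the torus of \S\ref{s:weights}.

Each $T(F)$-orbit in $A$ becomes the orbit of the base point after $\bar B$ is conjugated by an element of $M_t(F)$. So it is enough to describe that orbit. Write $Z=Z_M+Z_U$ according to $\n=(\n\cap\mathfrak m)\oplus\fu_t$. Then $\tau_1Z=Z+\iota(Z_M)$. For $a\in T(F)$ and $Z\in\n_1$ we get $\Phi_m(a,Z)=\Phi_m(1,aZa^{-1})$, with
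$$\Phi_m(1,Z)=\psi(\ell(Z_U))\,\one\bigl[\,|Z_M+\iota(Z_M)|_\s\le q^{-m}\bigr].$$
The elements $Z_M+\iota(Z_M)$ are Jacobi matrices, as in \cite{S2}. On the space of a root $\beta$ of $\n\cap\mathfrak m$, the map $\tau_a-1$ is $\beta(a)^2\iota$.

\begin{lem}\label{lem:flat}
Fix $m$, a regular $Z$, and a small compact open subgroup $T_0\subset T(F)$. There is $\Phi^\flat_m\in C_c^\infty(\n_1)$ such that, for $a\in T(F)$, the average of $\one_{A_\epsilon}\Phi_m(\cdot,Z_1)$ over $aT_0$ equals $\Phi^\flat_m(aZ_1a^{-1})$.
\end{lem}

\begin{proof}
The condition $a\in A_\epsilon$ is a compact open condition on the $\mathfrak m$-component of $aZ_1a^{-1}$, and $\Phi_m(1,\cdot)$ is locally constant. Suppose we know that $\ell$ is nonzero on each simple root space $\g_\alpha$ of $\fu_t\otimes\overline F$. Then averaging over the intersection of $T_0$ with the center of $M_t$ gives zero as soon as the $\fu_t$-component is large, and the lemma follows.

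Suppose then that $\ell(\g_\alpha)=0$. The line $\g_\alpha$ is $\bar B_M$-stable and $H_{0,t}\bar B_M$ is dense in $M_t$. So $\ell$ vanishes on the $M_t$-module generated by $\g_\alpha$. The coweight dual to $\alpha$ acts trivially on the other summands of $\fu_t/[\fu_t,\fu_t]$, so it fixes $\ell|_{\fu_t}$. Being $t$-invariant, $\ell|_\fu$ factors through the projection $\fu\to\fu_t$. So this coweight fixes $\ell|_\fu$, and lies in $\mathfrak t^\iota=\s$. This is absurd, since $\s$ is central in $\g_t$.
\end{proof}

Let $A_T$ be the maximal split subtorus of $T$ on which $\iota$ is inversion. Then $\tL=Z_G(A_T)t$ is a $\iota$-split Levi subspace contained in $\tM$, and $A_{\tL,\iota}=A_T$. Put $Y_{\tQ}(x)=Y_{\tQ}-H_{\iota(\tQ)}(x)$, where $\tQ$ runs over the $\iota$-split parabolic subspaces with Levi component $\tL$. Let $\Gamma_{\tL}(\cdot,Y(x))$ be the characteristic function of the convex hull of these points, modulo $\mathcal A_{\tG}$. Consider the integral
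\begin{equation}\label{eq:hull}
\int_{(T\cap H_t)(F)A_{\tG}(F)\backslash T(F)}\Gamma_{\tL}\bigl(H_{\tL}(a),Y(x)\bigr)\,\Phi_m^\flat(aZ_1a^{-1})\,da,
\end{equation}
where the quotient measure is normalized by means of $c$.

\begin{prop}\label{prop:symweight}
There is a finite-dimensional, translation-invariant space $\mathcal Q$ of quasi-polynomials on $\Lambda$, independent of $t,x,Z,m$, with the following properties.
\begin{enumerate}
\item For $d(Y)$ large, the sum of the integrals \eqref{eq:hull} over the $T(F)$-orbits in $A$ equals $P_m(Y)$, for some $P_m\in\mathcal Q$.
\item The finite part $v_Y(x,Z)=\fp_mP_m(Y)$ exists and belongs to $\mathcal Q$.
\item Let $Y_0,Y_1\in\Lambda$ with $d(Y_1)>0$. The weights of the truncation $\kappa_n=\kappa_{Y_0+nY_1,\,n}$ are $v_{Y_0+nY_1}(x,Z)$.
\end{enumerate}
\end{prop}

\begin{proof}
We use the following property of a basis of simple roots:
\begin{itemize}
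\item[$(*)$] If $\varpi_\alpha(X)>0$ for some $\alpha$, then for some $\alpha$ we have both $\varpi_\alpha(X)>0$ and $\alpha(X)>0$.
\end{itemize}
Indeed, put $X_+=\sum\max(0,\varpi_\alpha(X))\alpha^\vee$. The basis is obtuse, so $(X,X_+)\ge(X_+,X_+)>0$.

Let $\mathcal C\subset\mathcal A_{\tL}$ be the cone on which the roots of $\n$ are $\le0$. Translate $a$ by a fixed element of $T(F)$, which we absorb into $x$ and $Z$. We may then assume that $\Phi^\flat_m(aZ_1a^{-1})\ne0$ implies $H_{\tL}(a)\in\mathcal C$. For such $a$ the form $\ell^a$ is bounded, as $\ell$ factors through $\fu_t$. This has two consequences. First, since $t^x\in\tH^{ax}(F)$, all these points $ax$ lie in $\X_n$ once $n$ is large. Second, $\mathcal C$ is a union of closed chambers of parabolic subspaces $\tQ$, and these satisfy $Q\subset\bar P$ by Lemma \ref{lem:dominant}.

Let $H_{\tL}(a)$ lie in the closed chamber of such a $\tQ$. We claim that, for $d(Y)$ large independently of $a$,
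\begin{equation}\label{eq:kappa}
\kappa_Y(ax)=\phi_{\tQ}\bigl(H_{\tL}(a)-Y_{\tQ}(x)\bigr)=\Gamma_{\tL}\bigl(H_{\tL}(a),Y(x)\bigr).
\end{equation}
The second equality is the usual description of a convex hull inside a chamber \cite[\S3]{A}. For the first, we may let $x$ vary in a compact set and assume that $a\in A_T(F)$. Then $\mathbf H(ax)=H_{\tL}(a)+O(1)$. By $(*)$, on both sides we may discard the inequalities indexed by those $\alpha$ for which $\alpha(H_{\tL}(a))<d(Y)-O(1)$. For any other $\alpha$, apply \eqref{eq:H} to the intersection $Q'$ of $\bar P$ with the parabolic subgroup that corresponds to $\varpi_\alpha$. It gives
$$\varpi_\alpha(\mathbf H(ax)-Y)=\varpi_\alpha\bigl(H_{\tL}(a)-Y_{\tQ}(x)\bigr).$$
This proves \eqref{eq:kappa}. By Lemma \ref{lem:flat} we conclude that, for the truncation in (3) and $n$ large, $w_{x,Z}(m,n)$ is the sum of the integrals \eqref{eq:hull} at $Y=Y_0+nY_1$.

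We now prove (1), one chamber at a time. Points on the walls are shared equally between the chambers that contain them. For $\alpha\in\Delta_{\tQ}$, let $a_\alpha\in A_T(F)$ be the value at a uniformizer of a fixed multiple of the fundamental coweight. Modulo $(T\cap H_t)(F)A_{\tG}(F)$, the elements of the chamber are written uniquely as $b\prod a_\alpha^{n_\alpha}$, with $n_\alpha\ge0$ and $b$ in a compact set.

The function $\Phi^\flat_m$ is locally constant on all of $\n_1$. So there is $C$ such that $\Phi^\flat_m(aZ_1a^{-1})$ depends only on the numbers $\min(n_\alpha,C)$ and on $b$ modulo an open subgroup. By \eqref{eq:kappa} and $(*)$, for $d(Y)$ large the integral \eqref{eq:hull} is therefore a finite linear combination of the cardinalities
$$\#\Bigl\{(n_\alpha)\in\N^I:\ \varpi_\beta\Bigl(\sum_{\alpha\in I}n_\alpha H_{\tL}(a_\alpha)\Bigr)\le\varpi_\beta(Y)+c_\beta\ \text{ for all }\beta\in I\Bigr\},$$
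where $I\subset\Delta_{\tQ}$ and the $c_\beta$ are constants. These count lattice points in polytopes which, for $d(Y)$ large, are combinatorial cubes with facets in fixed directions. So they are quasi-polynomials in $Y$ \cite{BV}. Their periods and degrees are bounded in terms of $\Lambda$ and the conjugacy class of $\tQ$. This gives $\mathcal Q$ and proves (1).

It follows that $[w_{x,Z}](m,n)=P_m(Y_0+nY_1)$ for all $n$. The left side has a finite part in $m$ by Lemma \ref{lem:P}. Since $Y_0$ is arbitrary and $\mathcal Q$ is finite-dimensional, (2) and (3) follow.
\end{proof}

\subsection{The proof of Theorem \ref{thm:B}}

Apply Theorem \ref{thm:A} to the truncations of Proposition \ref{prop:symweight}(3). Taking $n=0$, we see that $J_Y(f)$ is defined for every $Y\in\Lambda$. By linearity it belongs to $\mathcal Q$. Moreover, whenever $d(Y_1)>0$,
\begin{equation}\label{eq:ray}
I_{Y+nY_1}(f)=J_{Y+nY_1}(f)\qquad\text{for $n$ large}.
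\end{equation}

Let $f$ be $K'$-bi-invariant and supported in $\{\sigma\le R\}$. Consider the polyhedron of Proposition \ref{prop:exact} that contains $Y$. By the Minkowski--Weyl theorem and Cramer's rule, we can write $Y=Y'+Y_1$, where $\|Y'\|\ll R$ and $Y_1$ is a rational point of the recession cone. If $d(Y)\ge C'R$ with $C'$ large, then $d(Y_1)>0$.

Replace $Y_1$ by a sufficiently divisible multiple. Then all the points $Y+nY_1$, for $n\geq0$, lie in the same piece, and $I_{Y+nY_1}(f)-J_{Y+nY_1}(f)$ is a polynomial in $n$. By \eqref{eq:ray} this polynomial is zero. Its value at $n=0$ gives $I_Y(f)=J_Y(f)$. This proves (1), with $C_f=C'R$ and $C'$ independent of $R$ and $f$ for fixed $K'$.

For (2), repeat \S\ref{s:schwartz} with the family $\kappa_{Y,R}$ and the space $\mathcal Q$. Both $I_Y(f_R)$ and $J_Y(f_R)$ are bounded by $p_k(f)R^{-k}(\|Y\|+R)^e$, and they are equal for $R\le d(Y)/C'$. Summing over $R$ completes the proof. \qed

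\begin{rmk}\label{rmk:coreg}\rm
Suppose that $(\tM,\tH_0)$ is coregular, so that $(D^{\tH_0})^2/D^{\tM}$ is locally bounded. Comparing orders of vanishing at $t$, we see that $\dim H_{0,t}-\mathrm{rk}\,H_{0,t}$ is at least the number of positive roots of $M_t$. If $t$ is critical, this forces $\h_{0,t}=\s_t$ and $M_t=T$. So only regular classes of $\tH_0$ occur in \eqref{eq:J}, and $\Phi_m(1,\cdot)$ is the Whittaker character, independently of $m$. Thus \eqref{eq:hull} is the integral that defines the weight in \cite[\S6.3]{BW}. The integral over the regular classes converges absolutely by {\it loc.\ cit.}, so the finite parts are ordinary limits and $J_Y(f)$ is the expression considered there.
\end{rmk}

\end{document}
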